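# Ergodicity of frame flows without curvature pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unitary frame flow of every closed Kähler manifold of negative sectional curvature is ergodic. This settles the case left open by Brin and Gromov in 1980. More generally, the frame flow is ergodic on the holonomy bundle of every closed negatively curved manifold with special holonomy. For holonomy $\mathrm{SO}(n)$, we prove the ergodicity conjectured by Brin for all real-analytic metrics in dimension four, and in every dimension when the curvature operator is nonpositive. No pinching is assumed. We also solve the holonomy inverse problem in arbitrary rank for semistable bundles over negatively curved Kähler manifolds, and disprove a conjecture of Cekić and Lefeuvre on that problem in odd dimensions.

## 1. Introduction

Throughout, $(M^n,g)$ is a closed connected smooth Riemannian manifold of negative sectional curvature, and $n\ge3$. The *frame flow* moves an orthonormal frame by parallel transport along the geodesic tangent to its first vector. It preserves the *holonomy bundle* $P$, which consists of the frames obtained from a fixed frame by parallel transport. It also preserves the natural smooth measure on $P$. The basic question is:

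> Is the frame flow always ergodic on $P$?

When the holonomy group is $\mathrm{SO}(n)$, $P$ is the oriented frame bundle, and Brin conjectured a positive answer [Br2, Conjecture 2.9]. When $M$ is Kähler, $P$ is the unitary frame bundle, and a positive answer was conjectured in [CLMS2].

### Previous results

Recall that $g$ is *$\delta$-pinched* if, after scaling, $-1\le\sec\le-\delta$.

* **Holonomy $\mathrm{SO}(n)$.** Brin and Gromov [BG] proved ergodicity for odd $n\neq7$. In the other dimensions it holds for an open dense set of metrics [Br2], and under pinching assumptions [BK, BP, CLMS1]. The best such result is the recent theorem of H. Zhang and S. Zhang [ZZ], who proved Brin's quarter-pinching conjecture: $\delta>1/4$ suffices.
* **Kähler manifolds of complex dimension $m$.** Brin and Gromov [BG] proved ergodicity for $m$ odd and for $m=2$. Cekić, Lefeuvre, Moroianu and Semmelmann [CLMS2] proved it for even $m\ge6$, $m\ne28$, if the holomorphic sectional curvature is strictly $\frac{308m+131}{336m+105}$-pinched. This constant exceeds $11/12$.
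* **Locally symmetric spaces** are covered by Moore's theorem [Mo].
* **Other bundles.** Cekić and Lefeuvre [CL2] proved an analogue of Brin's conjecture for vector bundles of rank $O(\sqrt n)$. Their result does not reach the tangent bundle.

### New results

**Theorem A.** *If the restricted holonomy group of $M$ is not $\mathrm{SO}(n)$, then the frame flow is ergodic on $P$. In particular, the unitary frame flow of every closed Kähler manifold of negative sectional curvature is ergodic.*

By [CLMS2], the unitary frame flow is then also mixing.

**Theorem B.** *If $n=4$ and $g$ is real-analytic, then the frame flow is ergodic on $P$. Thus, for oriented $M$, the flow on the oriented frame bundle is ergodic if and only if the universal cover of $(M,g)$ is not Kähler.*

Einstein metrics are analytic [Be, Theorem 5.26]. So Theorem B applies to all negatively curved Einstein four-manifolds, including those of [FP].

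**Theorem C.** *If the curvature operator of $M$ is nonpositive, then the frame flow is ergodic on $P$.*

This hypothesis implies no pinching bound. For example, it holds for the warped metrics on Gromov–Thurston branched covers [GT].

The method also applies to the *holonomy inverse problem*: do the traces of the holonomies along oriented closed geodesics determine a metric connection up to gauge? Cekić and Lefeuvre [CL2, Theorem 4.5] proved that they do under a rank bound which forces the real rank to be less than $n$. They conjectured that they always do when $n$ is odd [CL2, Conjecture 4.1].

**Theorem D.**

1. *Let $M$ be Kähler. Let $E_1,E_2$ be holomorphic vector bundles of any rank, slope-semistable with respect to $K_M$, with arbitrary Hermitian metrics. If their Chern connections have the same holonomy traces along all oriented primitive closed geodesics, then they are unitarily gauge equivalent.*
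2. *On every $M$, there are two metric connections on $TM$ which have conjugate holonomies along every closed geodesic but are not gauge equivalent. Hence [CL2, Conjecture 4.1] is false.*

We do not prove Brin's conjecture in full. Outside Theorem C and the results quoted above, it remains open for non-analytic metrics in dimension four, for even $n\ge6$, and for $n=7$.

### Method

As in [CL2, CLMS1], non-ergodicity produces a flow-invariant tensor that is polynomial in the velocity. In [CLMS1, CLMS2, ZZ] such tensors are excluded by energy estimates, and pinching is needed to control a curvature term of indefinite sign.

In the Kähler case we avoid this estimate. Repeated differentiation turns the invariant into a holomorphic tensor. That tensor is then controlled by a different metric, the Kähler–Einstein metric of Aubin and Yau.

In dimension four we restrict the invariant to the projectivised complex null cone $\mathbb P^1\times\mathbb P^1$. A logarithmic Bochner inequality constrains the bidegree of every invariant divisor. The quaternionic structure forces two divisors whose bidegrees cannot both satisfy the constraint.

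## 2. Preliminaries

### 2.1. The holonomy bundle

The metric is locally irreducible and not Ricci-flat. By Berger's classification [Be, Chapter 10], the restricted holonomy group $G$ is one of
$$\mathrm{SO}(n),\qquad \mathrm U(n/2),\qquad \mathrm{Sp}(n/4)\mathrm{Sp}(1)\ \ (n\ge8),\qquad \mathrm{Spin}(9).$$
In the last case $M$ is a quotient of the Cayley hyperbolic plane.

Each of these groups has finite index in its normaliser in $\mathrm O(n)$. Replacing $M$ by the finite cover $P/G$ changes neither $P$ nor the flow. We therefore assume that the holonomy group is $G$. Since $G$ is transitive on the unit sphere, $P$ is a principal bundle over the unit tangent bundle $\pi:SM\to M$. Its group is the stabiliser $K\subset G$ of $e_1$.

Inner products $\langle\cdot,\cdot\rangle$ are extended complex bilinearly. We identify $\Lambda^2\mathbb R^n$ with $\mathfrak{so}(n)$ by $(a\wedge b)c=\langle a,c\rangle b-\langle b,c\rangle a$, and put
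$$\mathcal R(a\wedge b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}.$$
Thus $\mathcal R$ is *minus* the usual curvature operator, and $\langle\mathcal R(a\wedge b),a\wedge b\rangle>0$ for real $a\wedge b\ne0$.

For $a\in\mathbb C^n$, let $B_a$ be the standard horizontal vector field on $P$. For $\xi\in\mathfrak g_{\mathbb C}$, let $\xi^*$ be the fundamental vertical field. These fields are divergence-free and satisfy
$$[\xi^*,\eta^*]=[\xi,\eta]^*,\qquad[\xi^*,B_a]=B_{\xi a},\qquad[B_a,B_b]=-\mathcal R(a\wedge b)^*,\tag{2.1}$$
where $\mathcal R$ is read in the frame $p\in P$.

### 2.2. Killing tensors

Let $E\to M$ be a Hermitian bundle with a unitary connection. An *$E$-valued Killing tensor of degree $k$* is a smooth section $f$ of $\mathrm{Sym}^kT^*M\otimes E$, regarded as a homogeneous polynomial in $v$, such that
$$(Df)(v):=(\nabla_vf)(v)=0 .$$
This identity then holds for complex $v$ too. A section of $\pi^*E$ is *invariant* if it is parallel along the orbits of the geodesic flow. Let $\mathcal N\to SM$ be the bundle with fibre $v^\perp$.

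We use three known results.

**(F1)** ([Br1]; [Le, Corollary 3.10].) There are a closed subgroup $L\subset K$ and a smooth flow-invariant principal $L$-subbundle $Q\subset P$ over $SM$ such that the flow on $P$ is ergodic if and only if $L=K$.

**(F2)** ([GPSU, Theorem 4.1].) A smooth invariant section of $\pi^*E$ is a finite sum of fibrewise spherical harmonics.

The even and odd parts of such a section are separately invariant. Homogenising them with powers of $|v|^2$ shows that each is the restriction of a Killing tensor.

**(F3)** ([BG]; [CLMS1, Theorem 3.8].) Suppose that $G=\mathrm{SO}(n)$ and that the flow is not ergodic. Then, on a finite cover of $M$ and for some $1\le \ell\le n-2$, there is either a nonzero smooth invariant section of $\Lambda^\ell\mathcal N$ or a smooth invariant subbundle of $\mathcal N$ of rank $\ell$. If $n=4$, there is a smooth invariant unit section of $\mathcal N$ that is odd in $v$.

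**Lemma 2.1.** *If all Killing tensors with values in tensor powers of $T_{\mathbb C}M$ are parallel, then the frame flow is ergodic on $P$.*

*Proof.* Suppose that $L\neq K$. By the Peter–Weyl theorem, some nontrivial irreducible representation of $K$ contains an $L$-fixed vector $w\ne0$. This representation occurs in a tensor power of $\mathbb C^n$, because $\mathbb C^n$ is faithful and self-dual.

Set $f(x,v)=p\cdot w$ for any $p\in Q_{(x,v)}$. This is a smooth invariant section. By (F2) and the hypothesis, it is the restriction of a sum of parallel tensors. So $f(x,hv)=hf(x,v)$ for every $h$ in the holonomy group at $x$. Taking all $h$ that fix $v$, we find that $w$ is $K$-fixed. This is a contradiction. ∎

## 3. Special holonomy

We need the algebraic fact behind the classical finite prolongation of the Killing equation in flat space.

**Lemma 3.1.** *Let $\Phi(y,z)$ be a polynomial on $\mathbb C^m\times\mathbb C^m$, homogeneous of degree $j$ in $y$ and of degree less than $j$ in $z$. If $(z\cdot\partial_y)\Phi=0$, then $\Phi=0$.*

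*Proof.* We may assume that $\Phi$ is homogeneous of degree $a<j$ in $z$. The operators $z\cdot\partial_y$, $y\cdot\partial_z$ and their commutator $z\cdot\partial_z-y\cdot\partial_y$ give a finite-dimensional representation of $\mathfrak{sl}_2$ on the polynomials of total degree $a+j$. A nonzero $\Phi$ would be a highest weight vector of weight $a-j<0$, which is impossible. ∎

### 3.1. Kähler manifolds

Let $M$ be Kähler, with holomorphic tangent bundle $T$ and cotangent bundle $\Omega$. The Ricci curvature is negative, so $K_M$ is ample. Slopes and semistability will refer to $K_M$. In particular, $\operatorname{slope}\Omega>0$.

By the Aubin–Yau theorem [Be, Chapter 11], $M$ has a Kähler–Einstein metric. Hence $T$ is semistable [Ko, §V.8]. Duals and tensor products of semistable bundles are semistable [HL, Theorem 3.1.4]. A semistable bundle with a nonzero holomorphic section has nonnegative slope.

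**Proposition 3.2.** *Let $E$ be a semistable holomorphic bundle, with any Hermitian metric and its Chern connection. Then every $E$-valued Killing tensor $f$ on $(M,g)$ is parallel. Moreover,*
$$f(e^{tJ}v)=e^{iw_0t}f(v),\qquad w_0=-\operatorname{slope}E/\operatorname{slope}\Omega .$$

*Proof.* Assume $f\neq0$. Write $v=z+\zeta$ with $z\in T^{1,0}$ and $\zeta\in T^{0,1}$. Decompose $f=\sum f_{a,b}$ by bidegree in $(z,\zeta)$. Let $w_+$ and $w_-$ be the largest and smallest values of $a-b$ among the components that are not identically zero.

Let $h=f_{a,b}$ be the component with $a-b=w_+$. The part of $Df=0$ of bidegree $(a+1,b)$ reads
$$(\nabla_zh)(z,\zeta)=0.\tag{3.1}$$

Let $\nabla'$ be the $(1,0)$-part of the connection. The Levi-Civita connection is torsion-free and preserves types. The curvatures of $TM$ and $E$ have type $(1,1)$. Therefore $(\nabla')^jh$ is symmetric in its $j$ derivative slots. For $y\in T^{1,0}$ put
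$$\Phi_j(y,z,\zeta)=\big((\nabla')^j_{y,\dots,y}h\big)(z,\zeta).$$
Differentiating the tensor identity (3.1) and using this symmetry gives $(z\cdot\partial_y)\Phi_j=0$. By Lemma 3.1, $(\nabla')^{a+1}h=0$.

Let $j\ge0$ be maximal with $u=(\nabla')^jh\not\equiv0$. Then $\nabla'u=0$, so the $(0,1)$-derivative of $\bar u$ vanishes. The metrics give parallel isomorphisms $(T^{0,1})^*\cong T$ and $\bar E\cong E^*$. Thus $\bar u$ is a nonzero *holomorphic* section of
$$T^{\otimes(a+j)}\otimes\Omega^{\otimes b}\otimes E^* .$$
This bundle is semistable, so its slope is nonnegative. That is,
$$w_++j\le w_0 .$$

Now apply the same argument to the $E^*$-valued Killing tensor $\bar f$. It gives $-w_-+j'\le-w_0$, where $j'\ge0$ is the corresponding maximal order. Hence
$$w_++j\le w_0\le w_--j'.$$
Since $w_-\le w_+$, we get $w_+=w_-=w_0$ and $j=j'=0$. So $f=h$, $\nabla'f=0$ and $\nabla'\bar f=0$. ∎

Every tensor power of $T_{\mathbb C}M$ is a parallel direct sum of bundles $T^{\otimes a}\otimes\Omega^{\otimes b}$ with their Chern connections. Proposition 3.2 and Lemma 2.1 therefore prove Theorem A for $G=\mathrm U(n/2)$.

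### 3.2. Quaternionic Kähler manifolds

**Proposition 3.3.** *If $G=\mathrm{Sp}(n/4)\mathrm{Sp}(1)$ with $n\ge8$, then every tensor-valued Killing tensor is parallel.*

*Proof.* The operator $\mathcal R$ vanishes on $\mathfrak g^\perp$. On $\mathfrak{sp}(1)$ it acts as a constant $c$, which is a positive multiple of $-\mathrm{scal}$ [Be, Chapter 14]. So $c>0$.

Let $H,N$ be the standard Cartan and raising elements of $\mathfrak{sp}(1)_{\mathbb C}=\mathfrak{sl}_2$. Then $\mathbb C^n=V_+\oplus V_-$, where $H=\pm1$ on $V_\pm$. These two subspaces are isotropic and conjugate, and $NV_+=0$.

For $z,z'\in V_+$, the bivector $z\wedge z'$ has $H$-weight $2$. Its projection to $\mathfrak g_{\mathbb C}$ is therefore a multiple of $N$. By (2.1), the fields $B_z$ with $z\in V_+$ preserve $\ker N^*$ and commute on it. They raise the $H^*$-weight by one. If $(z_i)$ is a unitary basis of $V_+$, then $\sum z_i\wedge\bar z_i=-H$, so
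$$\sum_i[B_{z_i},B_{\bar z_i}]=cH^*.\tag{3.2}$$

Let $f\ne0$ be a Killing tensor. Its components in the frame $p$ span a finite-dimensional $\mathfrak{sl}_2$-module of functions on $P$. Let $w\ge0$ be the largest weight of this module, and let $h$ be the part of $f$ of $H^*$-weight $w$. Then $N^*h=0$. The part of $Df=0$ of weight $w+1$ is
$$B_zh(z+\zeta)=0\qquad(z\in V_+,\ \zeta\in V_-).$$
For $y\in V_+$ put $\Phi_j=B_y^{\,j}h(z+\zeta)$. As before, $(z\cdot\partial_y)\Phi_j=0$. By Lemma 3.1, $\Phi_j=0$ for $j>\deg f$.

Take $j$ maximal with $\Phi_j\not\equiv0$. Let $u$ be any scalar component of $\Phi_j$ at fixed $y,z,\zeta$. Then $H^*u=(w+j)u$. Polarising $\Phi_{j+1}=0$ gives $B_{z_i}u=0$. Integrating (3.2) against $\bar u$ yields
$$c\,(w+j)\|u\|^2=-\sum_i\|B_{\bar z_i}u\|^2 .$$
Hence $w=j=0$. So $f=h$, and all horizontal derivatives of $f$ vanish. ∎

Lemma 2.1 now gives ergodicity in the quaternionic case. If $G=\mathrm{Spin}(9)$, then $P=\Gamma\backslash F_4^{-20}$ for a lattice $\Gamma$, and the flow is ergodic by Moore's theorem [Mo]. **This proves Theorem A.**

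## 4. Dimension four

By Theorem A we may assume that $G=\mathrm{SO}(4)$.

### 4.1. Notation

Identify $\mathbb R^4$ with the quaternions $\mathbb R\cdot\mathrm{SU}(2)$, and $\mathbb C^4$ with $M_2(\mathbb C)$. Then $q(v):=\langle v,v\rangle=\det v$. Let $v^\vee$ be the adjugate matrix, so that
$$vv^\vee=v^\vee v=q(v)I,\qquad 2\langle a,b\rangle=\operatorname{tr}(ab^\vee).$$
The double cover $\mathrm{SU}(2)\times\mathrm{SU}(2)$ of $\mathrm{SO}(4)$ acts by $v\mapsto A_1vA_2^T$. The null vectors are the matrices $v=\lambda\mu^T$ with $\lambda,\mu\in\mathbb C^2$. Transposition reverses orientation and exchanges $\lambda$ and $\mu$.

Put $\mathsf j(z_1,z_2)=(-\bar z_2,\bar z_1)$, so $\mathsf j^2=-1$. Conjugation with respect to $\mathbb R^4$ is $\bar v=\mathsf jv\mathsf j^{-1}$. It sends $\lambda\mu^T$ to $(\mathsf j\lambda)(\mathsf j\mu)^T$.

For $d_1+d_2$ even, let $S^{d_1,d_2}\to M$ be the associated bundle of polynomials of bidegree $(d_1,d_2)$ in $(\lambda,\mu)$. Define
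$$(Ds)(\lambda,\mu)=(\nabla_{\lambda\mu^T}s)(\lambda,\mu),\qquad s^\dagger(\lambda,\mu)=\overline{s(\mathsf j\lambda,\mathsf j\mu)} .$$
Then $D$ is a derivation of bidegree $(1,1)$ and commutes with $\dagger$. Sections of $S^{1,1}$ are the same as complex $1$-forms.

Let $\star$ act by $+1$ on the first ideal of $\mathfrak{so}(4)$ and by $-1$ on the second. Up to sign, it is the Hodge star. A real bivector $\xi$ is decomposable exactly when $\langle\star\xi,\xi\rangle=0$, and $\mathcal R$ is positive on the nonzero decomposable bivectors.

By Finsler's lemma, known in this context as Thorpe's trick [Th], at each point $\mathcal R+\kappa\star$ is positive definite for some $\kappa\in\mathbb R$. This condition is open, and convex in $\kappa$. A partition of unity gives $\kappa\in C^\infty(M)$ and a constant $c_0>0$ with
$$\mathcal R+\kappa\star\ \ge\ c_0\,\mathrm{Id}.\tag{4.1}$$
We fix this $\kappa$.

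### 4.2. A logarithmic Bochner inequality

The next result does not require analyticity.

**Proposition 4.1.** *Let $s$ be a smooth section of $S^{d_1,d_2}$ that is nonzero at almost every point of $M$. Suppose that $Ds=\theta s$ for a smooth complex $1$-form $\theta$. Then*
$$(d_1-d_2)\int_M\kappa\ \ge\ c_0\,(d_1+d_2)\operatorname{vol}(M).$$

*Proof.* **Step 1: algebraic conventions.** Let $H_j,N_j$ ($j=1,2$) be the matrices $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ in the two factors of $\mathfrak{so}(4)_{\mathbb C}=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Conjugation with respect to $\mathfrak{so}(4)$ gives $\bar N_j=-N_j^T$. So $[N_i,\bar N_j]=-\delta_{ij}H_j$.

Put $H=H_1+H_2$, $\lambda_0=(1,0)^T$ and $v_0=2\lambda_0\lambda_0^T$. Then $\langle v_0,\bar v_0\rangle=2$ and $v_0\wedge\bar v_0=-H$. In particular $\langle H,H\rangle=-4$, so the invariant form equals $-\operatorname{tr}(\xi\eta)$ on each factor. Thus
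$$\langle H_j,H_j\rangle=-2,\qquad\langle N_j,\bar N_j\rangle=1,$$
and every $\xi\in\mathfrak{so}(4)_{\mathbb C}$ expands as
$$\xi=\sum_j\Big(-\tfrac12\langle\xi,H_j\rangle H_j+\langle\xi,N_j\rangle\bar N_j+\langle\xi,\bar N_j\rangle N_j\Big).\tag{4.2}$$

We now omit the stars on vertical fields. Let $h(p)$ be the value at $(\lambda_0,\lambda_0)$ of $s$ read in the frame $p$. Put $X=B_{v_0}$ and $\vartheta(p)=\theta(pv_0)$. Then $h\ne0$ almost everywhere on $P$, and
$$N_jh=0,\qquad H_jh=d_jh,\qquad N_i\bar N_jh=-\delta_{ij}d_jh,\qquad Xh=\vartheta h.\tag{4.3}$$

**Step 2: an equation in divergence form.** For fixed $\alpha,\beta$, regard $r(\alpha,\beta)=\langle\mathcal R\alpha,\beta\rangle$ as a function on $P$. Its derivative along a vertical field $\xi$ is $r([\xi,\alpha],\beta)+r(\alpha,[\xi,\beta])$.

By (2.1), $[X,\bar X]$ is the vertical field $\mathcal RH$. By (4.2) and (4.3),
$$[X,\bar X]h=\sum_j\Big(-\tfrac12d_j\,r(H,H_j)\,h+r(H,N_j)\,\bar N_jh\Big).\tag{4.4}$$

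Define $a_{ij}=\langle(\mathcal R+\kappa\star)\bar N_i,N_j\rangle$. By (4.1), this Hermitian matrix is at least $c_0I$. The function $\kappa$ is constant on the fibres of $P\to M$, so $\sum_iN_ia_{ij}=-r(H,N_j)$. Hence
$$\sum_{i,j}N_i(a_{ij}\bar N_jh)=-\sum_j\Big(r(H,N_j)\,\bar N_jh+d_ja_{jj}h\Big).\tag{4.5}$$

When we add (4.4) and (4.5), the terms in $\bar N_jh$ cancel. Using $Xh=\vartheta h$, we obtain
$$(X-\vartheta)\bar Xh+\sum_{i,j}N_i(a_{ij}\bar N_jh)=(\bar X\vartheta-W)h,\tag{4.6}$$
where
$$W=(d_1-d_2)\kappa+\sum_jd_j\Big(\tfrac12r(H,H_j)+r(\bar N_j,N_j)\Big).$$

By Schur's lemma, the average of $\mathcal R$ over a fibre acts as a scalar $\rho_j$ on the $j$-th ideal. The last bracket therefore has fibre average $-\rho_j+\rho_j=0$. Also $\int_P\bar X\vartheta=0$. With fibres of volume one, this gives
$$\int_P(W-\bar X\vartheta)=(d_1-d_2)\int_M\kappa.\tag{4.7}$$

**Step 3: testing against a regularisation of $1/h$.** For $\varepsilon>0$ put
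$$\varphi=\frac{\bar h}{|h|^2+\varepsilon},\qquad\omega=\frac{\varepsilon}{(|h|^2+\varepsilon)^2}.$$
From (4.3) we compute
$$N_i\varphi=\omega\,\overline{\bar N_ih},\qquad(X+\vartheta)\varphi=\omega\,\big(\overline{\bar Xh}+\vartheta\bar h\big).$$
Multiply (4.6) by $\varphi$ and integrate by parts:
$$\int_P(W-\bar X\vartheta)\,h\varphi=\int_P\omega\Big(|\bar Xh|^2+\vartheta\bar h\,\bar Xh+\sum_{i,j}a_{ij}\,\bar N_jh\,\overline{\bar N_ih}\Big).$$
In the same way, $N_j\bar N_jh=-d_jh$ gives
$$\int_P\omega|\bar N_jh|^2=d_j\int_Ph\varphi.$$
Taking real parts and completing the square, we get
$$\operatorname{Re}\int_P(W-\bar X\vartheta)\,h\varphi\ \ge\ c_0(d_1+d_2)\int_Ph\varphi-\frac14\int_P|\vartheta|^2\,\omega|h|^2 .$$
The functions $h\varphi$ and $\omega|h|^2$ take values in $[0,1]$. As $\varepsilon\to0$ they tend almost everywhere to $1$ and $0$ respectively. Dominated convergence and (4.7) finish the proof. ∎

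The form $\theta$ does not appear in the conclusion. This allows us to apply the inequality to the individual factors of an invariant polynomial.

### 4.3. Proof of Theorem B

Suppose that $g$ is analytic and that the flow is not ergodic. Pass to a connected finite cover as in (F3). Its holonomy group is still $\mathrm{SO}(4)$. By (F2) there is a real $TM$-valued Killing tensor $f$ of odd degree $2\ell+1$ with
$$\langle f(v),v\rangle=0,\qquad q(f(v))=q(v)^{2\ell+1}.\tag{4.8}$$
Choose $\ell$ minimal. Then $f$ does not vanish identically on the null cone. Otherwise $f/q$ would be such a tensor of lower degree.

The Killing operator $D$ has injective symbol. So $D^*Df=0$ is an elliptic system with analytic coefficients, and $f$ is analytic [MN].

**Step 1: a nilpotent invariant.** Let $v=\lambda\mu^T\ne0$. By (4.8), $f(v)=\lambda'\mu'^T$ is null, and
$$0=2\langle f(v),v\rangle=\det(\lambda,\lambda')\det(\mu,\mu').$$
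So $f(v)v^\vee=0$ or $v^\vee f(v)=0$. The nonzero null vectors in $T_{\mathbb C}M$ form a connected analytic manifold. One of the two identities therefore holds on all of it. After reversing orientation if necessary, it is the first.

Thus $f(v)v^\vee=q(v)U(v)$, where $U$ is analytic in $x$ and polynomial of degree $2\ell$ in $v$. It is a Killing tensor with values in the bundle associated with the action $U\mapsto A_1UA_1^{-1}$. It satisfies
$$f(v)=U(v)v,\qquad\operatorname{tr}U=0,\qquad\det U=q^{2\ell},\qquad U(\bar v)=\mathsf jU(v)\mathsf j^{-1}.\tag{4.9}$$

If $\ell=0$, then $U$ is parallel and $v\mapsto Uv$ is a parallel complex structure. This contradicts $G=\mathrm{SO}(4)$. So $\ell\ge1$.

From now on we restrict $U$ to $v=\lambda\mu^T$. It becomes a *nilpotent* matrix of bidegree $(2\ell,2\ell)$. Put
$$F=\det(U\lambda,\lambda)\in C^\infty(M,S^{2\ell+2,2\ell}).$$
The section $F$ is obtained from $U$ by a parallel contraction, so $DF=0$.

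We claim that $F\not\equiv0$. Otherwise $\lambda$ is always an eigenvector of the nilpotent matrix $U$, so $U\lambda=0$. Then $f=U\lambda\mu^T$ vanishes on the null cone, which we have excluded. By analyticity, $F$ does not vanish identically over any nonempty open set.

**Step 2: factorisation.** Choose local analytic coordinates and an analytic oriented orthonormal frame. Extend all coefficients holomorphically to a polydisc $\Delta\subset\mathbb C^4$ with real centre.

The manifold $Y=\Delta\times\mathbb P^1\times\mathbb P^1$ has Picard group $\mathbb Z^2$. So every effective divisor on $Y$ is defined by a bihomogeneous polynomial in $(\lambda,\mu)$ with coefficients in $\mathcal O(\Delta)$. This polynomial is unique up to a unit of $\mathcal O(\Delta)$.

Let $\sigma$ define the greatest common divisor of the entries of $U$. Write
$$U=\sigma U_0,\qquad U_0=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix}.$$
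The zero set of $U_0$ has codimension at least two in $Y$, and $\alpha^2=-\beta\gamma$. Hence $\beta$ and $\gamma$ have no common factor. Units of $\mathcal O(\Delta)$ have square roots, so we can write
$$\beta=\psi_1^2,\qquad\gamma=-\psi_2^2,\qquad\alpha=-\psi_1\psi_2.$$
Here $\psi=(\psi_1,\psi_2)^T$ is bihomogeneous, say of bidegree $(a,b)$, and vanishes in codimension at least two. We have $U_0\xi=\det(\psi,\xi)\psi$ for $\xi\in\mathbb C^2$. Therefore
$$F=\sigma\tau,\qquad\tau=\det(\psi,\lambda)^2,$$
with
$$\operatorname{bideg}\sigma=(2\ell-2a,\,2\ell-2b),\qquad\operatorname{bideg}\tau=(2a+2,\,2b).\tag{4.10}$$

**Step 3: $a+b$ is odd.** Put $\hat\psi(x,\lambda,\mu)=\mathsf j\,\psi(\bar x,\mathsf j\lambda,\mathsf j\mu)$. This is holomorphic of bidegree $(a,b)$. By the last identity in (4.9), $U\hat\psi=0$.

So $\hat\psi=c\,\psi$ for a function $c$ on $Y$ that is holomorphic off the zero set of $\psi$. That set has codimension at least two. Hence $c$ extends holomorphically to $Y$, and so depends only on $x$.

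Applying the operation $\psi\mapsto\hat\psi$ twice multiplies $\psi$ by $-(-1)^{a+b}$. It follows that
$$|c(x)|^2=-(-1)^{a+b}$$
for real $x$. Thus $a+b$ is odd. In particular, neither bidegree in (4.10) is $(0,0)$.

**Step 4: both factors satisfy the inequality.** In the local frame, $D$ acts as a derivation on polynomials with coefficients in $\mathcal O(\Delta)$. Applied entry by entry, the Killing equation reads $DU=[U,\Gamma(\lambda\mu^T)]$, where $\Gamma$ is the connection form. Consequently $(D\sigma)U_0$ is divisible by $\sigma$.

Since $U_0$ vanishes in codimension at least two, $\theta=D\sigma/\sigma$ is holomorphic, of bidegree $(1,1)$. Together with $DF=0$, this gives
$$D\sigma=\theta\sigma,\qquad D\tau=-\theta\tau .$$

Cover $M$ by finitely many such charts, with local sections $\sigma_i$ and $\tau_i$. The divisor of $U$ does not depend on the frame. So on overlaps the $\sigma_i$ differ by nowhere vanishing functions on $M$, and so do the $\tau_i$. In particular, $(a,b)$ is the same in all charts.

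The products $\sigma_i\sigma_i^\dagger$ differ by *positive* functions. For a subordinate partition of unity $(\chi_i)$, the global section
$$s=\sum_i\chi_i\,\sigma_i\sigma_i^\dagger$$
is therefore locally a positive smooth multiple of $\sigma_i\sigma_i^\dagger$. It is nonzero almost everywhere, and locally $Ds=\theta's$ for a smooth $1$-form $\theta'$. These forms agree on overlaps, because $s$ is nonzero on a dense set.

So Proposition 4.1 applies to $s$, whose bidegree is twice that of $\sigma$. It applies in the same way to $\sum\chi_i\tau_i\tau_i^\dagger$. By (4.10) and Step 3 we obtain
$$(b-a)\int_M\kappa>0,\qquad\big(1-(b-a)\big)\int_M\kappa>0 .$$
Adding these shows that $\int_M\kappa>0$. Then $0<b-a<1$, which is impossible for integers. **This proves Theorem B.** ∎

## 5. Nonpositive curvature operator

We subtract two classical Weitzenböck formulas, the one for symmetric tensors (see [HMS]) and the one for differential forms.

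**Proposition 5.1.** *If $\mathcal R\ge0$, then every Killing tensor with values in $\Lambda^\ell T^*M$ is parallel.*

*Proof.* Give the polynomials on $T_xM$ the $\mathrm O(n)$-invariant inner product for which $|1|=1$ and $\partial_i=\partial/\partial v_i$ is adjoint to multiplication by $v_i$. Let $\epsilon_i$ and $\iota_i$ denote exterior and interior multiplication by $e_i$.

On sections of $\mathrm{Sym}\,T^*M\otimes\Lambda T^*M$, consider $D=\sum v_i\nabla_i$ and $d=\sum\epsilon_i\nabla_i$. Write $R_{ji}=\nabla^2_{j,i}-\nabla^2_{i,j}$. The relations $[\partial_i,v_j]=\delta_{ij}$ and $\iota_i\epsilon_j+\epsilon_j\iota_i=\delta_{ij}$ give
$$\begin{aligned}D^*D-DD^*&=\nabla^*\nabla+\sum_{i,j}v_j\partial_iR_{ji},\\ d^*d+dd^*&=\nabla^*\nabla-\sum_{i,j}\epsilon_j\iota_iR_{ji}.\end{aligned}\tag{5.1}$$

The action of $\mathfrak{so}(n)$ on this bundle is
$$\rho(e_i\wedge e_j)=v_j\partial_i-v_i\partial_j+\epsilon_j\iota_i-\epsilon_i\iota_j,$$
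and $R_{ji}=-\rho(\mathcal R(e_i\wedge e_j))$. At each point, let $(\xi_\alpha)$ be an orthonormal eigenbasis of $\mathcal R$, with eigenvalues $\nu_\alpha\ge0$. The difference of the two right-hand sides of (5.1) is then $-\sum\nu_\alpha\rho(\xi_\alpha)^2$. Hence
$$\|Df\|^2=\|D^*f\|^2+\|df\|^2+\|d^*f\|^2+\int_M\sum_\alpha\nu_\alpha|\rho(\xi_\alpha)f|^2 .$$
If $Df=0$, every term on the right vanishes. In particular $R_{ji}f=0$ for all $i,j$. The second line of (5.1) then gives $\nabla f=0$. ∎

*Proof of Theorem C.* By Theorem A we may assume that $G=\mathrm{SO}(n)$. Suppose that the flow is not ergodic, and apply (F3).

If (F3) gives an invariant subbundle, pass to a further cover of $M$ of degree at most two on which the subbundle is orientable. This is possible because $\pi_1(SM)=\pi_1(M)$. Then take its unit volume form.

In either case we have a nonzero smooth invariant section $f$ of $\Lambda^\ell\mathcal N$, with $1\le\ell\le n-2$. By (F2) and Proposition 5.1, $f$ is equivariant under the holonomy group. So $f(x,v)\in\Lambda^\ell v^\perp$ is fixed by $\mathrm{SO}(v^\perp)$. This forces $f=0$, a contradiction. ∎

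## 6. The holonomy inverse problem

*Proof of Theorem D(1).* Equality of the traces gives a smooth invariant section $\phi$ of $\pi^*\mathrm{Hom}(E_1,E_2)$ which is a unitary isomorphism at each point. This is the non-Abelian Livšic theorem of [CL1]; see also the proof of [CL2, Theorem 4.5].

The bundle $\mathrm{Hom}(E_1,E_2)$ is semistable. By (F2) and Proposition 3.2, $\phi$ is the restriction of a sum of parallel tensors, and $\phi(e^{tJ}v)=e^{iw_0t}\phi(v)$.

The loop $t\mapsto\det\phi(e^{tJ}v)$, $0\le t\le2\pi$, has winding number $w_0\operatorname{rank}E_1$. The sphere $S_xM$ is simply connected, so $w_0=0$.

Let $\gamma$ be *any* loop at $x$. Denote its holonomies on $T_xM$, $E_1$ and $E_2$ by $h$, $h_1$ and $h_2$. Since $\phi$ comes from parallel tensors,
$$\phi(hv)=h_2\,\phi(v)\,h_1^{-1}.$$
The unitary map $h$ has a unit eigenvector $v$, and for this vector $\phi(hv)=\phi(v)$. Hence $\operatorname{tr}h_1=\operatorname{tr}h_2$.

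The two unitary holonomy representations thus have the same character, so they are unitarily equivalent. An intertwiner extends by parallel transport to a parallel unitary isomorphism $E_1\to E_2$. ∎

*Proof of Theorem D(2).* Fix $x_0\in M$ and a vector field $w$ with $w(x_0)=0$ and $\nabla w(x_0)=\mathrm{Id}$. Define metric connections on $TM$ by
$$\nabla^\pm_Y=\nabla_Y\pm Y\wedge w .$$
Along a geodesic with unit velocity $v$, the reflection $\phi=I-2v\otimes v$ is parallel for $\nabla$. It satisfies $\phi\,(v\wedge w)\,\phi^{-1}=-v\wedge w$. Thus $\phi$ intertwines parallel transport for $\nabla^+$ and $\nabla^-$ along every geodesic. In particular, their holonomies along closed geodesics are conjugate.

At $x_0$ the curvatures of $\nabla^\pm$ are $\mathcal R\mp2\,\mathrm{Id}$. These have different Hilbert–Schmidt norms, because $\operatorname{tr}\mathcal R>0$. So the connections are not gauge equivalent. ∎

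When $n=2^k+1$, [CL2, Theorem 4.5] covers all real ranks up to $n-1$. The example has rank $n$, so that bound is sharp in these dimensions.
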